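\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathfrak d}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}

\title[Nonuniqueness for fully nonlinear equations]{Nonuniqueness in inverse problems for fully nonlinear elliptic equations}
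\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Inverse problems, fully nonlinear equations, non-divergence Calder\'on problem, Runge approximation.}
\subjclass[2020]{35R30, 35J60, 35J25, 35B60}

\begin{document}

\begin{abstract}
In every dimension $n\ge3$, a smooth uniformly elliptic equation
\[
F(x,D^2u)=f\quad\text{in }\Omega
\]
need not be determined by its full Dirichlet-to-Neumann map, even up to the natural gauge. The same holds for the source when $F$ is known. The cause is a strong failure of nonlinear Runge approximation. We construct an equation whose solutions, for all boundary values, have their Hessians in one arbitrarily narrow cone on a fixed ball.

We also give a full-data counterexample to the linear Calder\'on problem in non-divergence form. It consists of two non-proportional uniformly elliptic matrices, each H\"older continuous except at $n+2$ points. Both results come from a screening theorem, which gives a multipole field compact support by changing the coefficients far from its source.
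\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article asks how much of a fully nonlinear elliptic equation can be read off from the boundary. Such equations govern the values of stochastic control problems and games. The nonlinearity encodes the available dynamics, the source is a running cost, and the boundary value is the payoff at exit. An observer who chooses the payoff freely may hope to bring every part of the nonlinearity into play. We show that this can be impossible in dimension three and higher.

Let $n\ge3$, let $\Omega\subset\R^n$ be any bounded smooth domain, and let $\cS$ be the space of real symmetric $n\times n$ matrices, with the Frobenius product $M:N$ and norm $|M|$. Consider
\begin{equation}\label{eq:main}
\begin{cases}F(x,D^2u)=f&\text{in }\Omega,\\ u=\varphi&\text{on }\p\Omega.\end{cases}
\end{equation}

\begin{assumption}\label{ass}
The function $F$ belongs to $C^\infty(\overline\Omega\times\cS)$, and
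\begin{enumerate}[(i)]
\item $C^{-1}I\le D_MF(x,M)\le CI$ for all $(x,M)$;
\item $|F(x,M)-F(y,M)|\le C_\alpha|x-y|^\alpha(1+|M|)$ for every $\alpha\in(0,1)$;
\item $F(x,M)=\tr M$ for $x$ near $\p\Omega$.
\end{enumerate}
\end{assumption}

By the maximum principle, \eqref{eq:main} has at most one classical solution $u_\varphi$. In all our examples it exists and is smooth for every $\varphi\in C^\infty(\p\Omega)$, so the Dirichlet-to-Neumann (DN) map $\Lambda_{F,f}(\varphi)=\p_\nu u_\varphi|_{\p\Omega}$ is defined. It has an evident invariance.

\begin{definition}
The pairs $(F_1,f_1)$ and $(F_2,f_2)$ are \emph{gauge equivalent} if there is $\psi\in C^2(\overline\Omega)$ with $\psi=\p_\nu\psi=0$ on $\p\Omega$ such that
\[
F_1(x,M)=f_1(x)\iff F_2(x,M+D^2\psi(x))=f_2(x).
\]
\end{definition}

\begin{enumerate}[label=\textbf{(IP)}]
\item Does $\Lambda_{F,f}$ determine $(F,f)$ up to gauge equivalence? Does it do so at least when $F$ is known?
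\end{enumerate}

C.-L.~Lin, Y.-H.~Lin and J.-N.~Wang \cite{LLW26} determined the source for a class of planar Hessian equations by linearizing twice. The smooth anisotropic Calder\'on problem, which is the linear step of this method, has since been solved for $n\ge3$ \cite{OA26a,CFKU26}. Nevertheless, both questions in (IP) have a negative answer.

\begin{theorem}\label{thm:main}
There is a trace-free $Q\in\cS$ with $|Q|=1$ for which the following holds. For every $\delta\in(0,\frac12)$ there are a ball $D\Subset\Omega$ and an operator $F$ satisfying Assumption~\ref{ass}, with $F(x,M)=\tr M$ for $x\in D$, such that:
\begin{enumerate}[(i)]
\item for $f=0$ and every $\varphi\in C^\infty(\p\Omega)$, problem \eqref{eq:main} has a solution $u_\varphi\in C^\infty(\overline\Omega)$;
\item for every such $\varphi$ and every $x\in D$,
\[
D^2u_\varphi(x)\in\mathcal C:=\{M\in\cS:\ |M-tQ|<\delta t\text{ for some }t\ge1\}.
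\]
\end{enumerate}
Consequently $\Lambda_{\widetilde F,0}=\Lambda_{F,0}$ for every $\widetilde F$ that satisfies Assumption~\ref{ass} and differs from $F$ only on $D\times(\cS\setminus\mathcal C)$.
\end{theorem}

Thus the equation in $D$ is invisible outside an arbitrarily narrow cone. Runge approximation fails as well: the equation in $D$ is Laplace's, but the zero function is not a limit of global solutions there. Each linearized equation, on the other hand, has smooth coefficients and the Runge property.

For the next two examples, fix a ball $D'\Subset D$ and $\chi\in C_c^\infty(D)$ with $0\le\chi\le1$ and $\chi=1$ on $D'$. Let $\theta\in C^\infty(\R)$ satisfy $0\le\theta'\le1$, $\theta=0$ on $[0,\infty)$ and $\theta''<0$ on $(-\infty,0)$. Observe that $Q:M>\frac12$ on $\mathcal C$.

\begin{example}[The equation is not determined]
For any smooth $q\ge0$ put
\[
F_q(x,M)=F(x,M)+\tfrac12\chi(x)\,\theta\big(Q:M+q(x)\big).
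\]
Then $\Lambda_{F_q,0}=\Lambda_{F,0}$. For $x\in D'$ the zero set of $F(x,\cdot)$ is a hyperplane and that of $F_q(x,\cdot)$ is not, so the equations are not gauge equivalent. In $D'$, the operator $F_q$ is a smoothed Bellman operator with two controls, and the running cost $q$ of the second control has no effect on the data.
\end{example}

\begin{example}[The source is not determined]
Keep the operator $F_0$ fixed. Let $0\neq\psi\in C_c^\infty(D')$ with $|D^2\psi|\le\frac12$. Then $u_\varphi+\psi$ solves $F_0(x,D^2u)=\Delta\psi$, so
\[
\Lambda_{F_0,\Delta\psi}=\Lambda_{F_0,0}.
\]
A gauge between these two equations would have to be $\psi$ itself. This would force $\theta(s+Q:D^2\psi)=\theta(s)$ for all $s\in\R$, hence $Q:D^2\psi=0$, hence $\psi=0$ by the Fourier transform. So the nonlinearity breaks the gauge, and still the source cannot be recovered.
\end{example}

Our second theorem concerns the linear step itself. In the plane, the DN map of $a(x):D^2u=0$ determines a smooth matrix $a$ up to a scalar factor \cite{LL25}, and this is the starting point of \cite{LLW26}.

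\begin{theorem}\label{thm:linear}
There are bounded, uniformly positive definite $a_1,a_2:\Omega\to\cS$, equal to $I$ near $\p\Omega$, such that:
\begin{enumerate}[(i)]
\item each $a_j$ is locally $C^\alpha$, for every $\alpha<1$, outside a set of $n+2$ points;
\item for every $\varphi\in C^\infty(\p\Omega)$, the problems $a_j:D^2u_j=0$, $u_j|_{\p\Omega}=\varphi$ have unique solutions in $W^{2,n}(\Omega)$, and $u_1=u_2$ near $\p\Omega$;
\item there is no scalar function $\mu$ with $a_2=\mu a_1$ almost everywhere.
\end{enumerate}
\end{theorem}

\begin{remark}
No smooth pair has these properties. For such a pair, \cite[Theorem~1.1]{CFKU26} would give a conformal diffeomorphism $\Phi$ between the two metrics and a multiplier $k$, both trivial on $\p\Omega$, such that $u\mapsto k\,(u\circ\Phi)$ takes solutions to solutions. Affine $u$ then give $k=1$ and $\Phi=\mathrm{Id}$.

We do not know whether the discontinuities in Theorem~\ref{thm:linear} can be removed. The operator in Theorem~\ref{thm:main} depends on $x$ and is not concave. It satisfies $|D_xF|\le C_\eps(1+|M|)^{1+\eps}$ for every $\eps>0$. We do not settle (IP) for concave $F$, or under this bound with $\eps=0$.
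\end{remark}

\medskip\noindent\textbf{Ideas of the proof.}
Operators with H\"older coefficients can have a solution that vanishes on one side of a hypersurface. The classical examples produce one special, rapidly oscillating solution. Proposition~\ref{prop:screen} shows that \emph{any} sufficiently decaying harmonic field can be ended in this way, both for a non-divergence operator and for its adjoint.

For the adjoint, this yields a compactly supported $v$ with $Q:D^2u(0)=\int v\,a:D^2u$. On a shell around the origin we then impose $\Delta u=\eta v\sqrt{1+|D^2u|^2}$. The integrand becomes nonnegative, so $Q:D^2u(0)$ is positive and controls the whole solution inside the shell. Mollifying $a$ at a scale depending on $|D^2u|$ makes the equation smooth at the cost of a small bounded error.

For Theorem~\ref{thm:linear}, we use that a non-divergence operator can have bounded solutions with point singularities. Screening makes such a solution $\rho$ equal to $1$ near the boundary. Division by $\rho$, followed by a change of variables, produces the second operator.

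\medskip\noindent\textbf{Earlier literature.}
For semilinear equations, gauge breaking was studied in \cite{LL22}. There the nonlinearity is recovered on the set reached by solutions, and this set can be proper \cite{IS94,JNS23}. Sources in Monge--Amp\`ere and Hessian equations were recovered in \cite{LL25,LLW26,CG26,Lin26}; see also \cite{UZ26}. We know of no earlier counterexample to (IP) for smooth uniformly elliptic $F(x,D^2u)$, or to the uniformly elliptic non-divergence Calder\'on problem with full data.

The failure of unique continuation is due to Pli\'s \cite{Pl63}, Miller \cite{Mi74} and Mandache \cite{Ma98}. The first step of Proposition~\ref{prop:layer} is a version of their construction. Daud\'e, Kamran and Nicoleau \cite{DKN19} combined it with a conformal factor to obtain nonuniqueness with partial data. Full-data nonuniqueness for bounded measurable conductivities was proved in \cite{OA26b}, with a conformal factor whose source is built from infinitely many nested cells. We take from \cite{DKN19,OA26b} the idea of dividing by $\rho$, and from \cite{OA26b} that of forcing all solutions to be compatible with its source. In non-divergence form, finitely many singularities of Gilbarg--Serrin type \cite{GS56} turn out to suffice.

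\medskip\noindent\textbf{Organization of the article.}
Section~\ref{sec:prel} collects linear facts. Section~\ref{sec:layer} builds the layer in which a solution ends, and Section~\ref{sec:screen} proves the screening result. The two theorems are deduced in Section~\ref{sec:ip}.

\section{Preliminaries}\label{sec:prel}

We write $B_r=B(0,r)$ and $C^{1-}=\bigcap_{\alpha<1}C^\alpha$, and $\Gamma$ is the decaying solution of $-\Delta\Gamma=\delta_0$. Maximum principles, the Alexandrov--Bakelman--Pucci (ABP) estimate, Harnack's inequality, and the Schauder and $W^{2,p}$ theories are used as in \cite{GT}.

A \emph{coefficient} is a bounded, uniformly positive definite map $a:\R^n\to\cS$ that equals $I$ outside a compact set and is locally $C^{1-}$ away from a finite, possibly empty, set of \emph{singular points}. Near each singular point $p$ we require
\begin{equation}\label{eq:sing}
a(x)=I+(2n-3)\frac{(x-p)\otimes(x-p)}{|x-p|^2}.
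\end{equation}
Put $L_au=a:D^2u$ and $L_a^*v=\p_{ij}(a^{ij}v)$. A solution of an equation for $L_a$ is \emph{regular} if it lies in $W^{2,n}_{\rm loc}$. A distributional solution of an equation for $L_a^*$ is \emph{regular} if it lies in $L^{n/(n-1)}_{\rm loc}$. We treat the direct and adjoint cases together:
\[
\text{(D)}\quad\cL_a=L_a,\ d=1;\qquad\qquad\text{(A)}\quad\cL_a=L_a^*,\ d=2.
\]

\subsection{The well-posedness}

\begin{lemma}\label{lem:wp}
Let $a$ be a coefficient, and let $g\in C_c^{1/2}(\R^n)$ vanish near its singular points.
\begin{enumerate}[(i)]
\item A bounded solution of $L_aw=0$ in a punctured neighborhood of a singular point $p$ has the form $c|x-p|^{1/2}+w_0$, where $w_0$ is a regular solution of class $C^1$ near $p$.
\item In a bounded smooth domain containing the singular points, $L_au=g$ has a unique $W^{2,n}$ solution with given smooth boundary values.
\item There is a unique regular solution $u_g$ of $L_au=g$ in $\R^n$ tending to $0$ at infinity. Moreover, if $z\in W^{2,n}_{\rm loc}(\R^n)$ tends to $0$ and is harmonic outside $B_R\supset\supp(a-I)$, then
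\begin{equation}\label{eq:abp}
\|z\|_{L^\infty}\le CR\|L_az\|_{L^n},
\end{equation}
where $C$ depends only on $n$ and the ellipticity bounds.
\item If a compactly supported measure $\ell$ annihilates affine functions, then $L_a^*v=\ell$ has a regular solution with $v=O(|x|^{-n})$ at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In polar coordinates about $p$,
\[
L_a=(2n-2)\p_r^2+(n-1)r^{-1}\p_r+r^{-2}\Delta_{\mathbb S^{n-1}}.
\]
On spherical harmonics of degree $k$, the radial exponents $s$ solve $(n-1)s(2s-1)=k(k+n-2)$. They are $0,\frac12$ for $k=0$ and $1,-\frac12$ for $k=1$. For $k\ge2$, one is negative and the other is at least some $\beta>1$. Boundedness excludes the negative exponents. By scaled interior estimates, $w-cr^{1/2}$ is an affine function plus a remainder whose derivatives of order $i\le2$ are $O(r^{\beta-i})$.

(ii) Uniqueness follows from the ABP estimate. For existence, cut off the second term of \eqref{eq:sing} radially at scale $\eps$ and solve the resulting problem. The solutions are uniformly bounded. Their spherical means about $p$ solve the radial equation and are smooth at $p$, so they are constant in a fixed neighborhood of $p$. A subsequential limit therefore has $c=0$ in (i).

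(iii) On $\p B_{2R}$ we have $|z|\le2^{2-n}\|z\|_{L^\infty}$, so the ABP estimate in $B_{2R}$ gives \eqref{eq:abp}. The same argument bounds the solutions with zero boundary values in large balls. This gives existence by exhaustion.

(iv) By \eqref{eq:abp}, the formula $\int vg=\ell(u_g)$ defines $v\in L^{n/(n-1)}_{\rm loc}$. Approximating $L_au$ in $L^n$ by admissible $g$ shows that $\int vL_au=\ell(u)$ for $u\in C_c^\infty$. Let $g$ be supported in $B(y,1)$ with $|y|$ large. On any fixed ball, $D^2(\Gamma*g)=O(|y|^{-n}\|g\|_{L^1})$. By \eqref{eq:abp}, the same bound holds for $u_g+\Gamma*g$. Hence $|\ell(u_g)|\le C|y|^{-n}\|g\|_{L^1}$.
\end{proof}

For smooth $a$, let $G(x,y)>0$ be the Green function, so that $L_aG(\cdot,y)=-\delta_y$ and $L_a^*G(x,\cdot)=-\delta_x$. The preceding proof shows that $G$ tends to $0$ at infinity in each variable.

\subsection{Absorbing a source}

Let $B$ be a ball or a box, and let $e\in C_c^\infty(B)$ be orthogonal to affine functions. Then
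\begin{equation}\label{eq:divdiv}
e=\p_{ij}E^{ij},\qquad E\in C_c^\infty(B;\cS),
\end{equation}
with $E$ depending linearly and continuously on $e$. Indeed, the compactly supported Poincar\'e lemma gives $e=\Div Z$. Since $\int Z_i=-\int x_ie=0$, it applies again to each $Z_i$, and we symmetrize the result.

Suppose now that $\cL_a\phi=e$. Put
\begin{equation}\label{eq:absorb}
h=-e\,\frac{D^2\phi}{|D^2\phi|^2}\ \text{ in case (D)},\qquad h=-\frac E\phi\ \text{ in case (A)}.
\end{equation}
Whenever the quotient is smooth, $\cL_{a+h}\phi=0$. A small source can thus be absorbed into the coefficient where the denominator does not vanish.

\section{The terminal layer}\label{sec:layer}

\begin{proposition}\label{prop:layer}
There are a bounded smooth domain $U$, an inner collar $N\subset U$ of $\p U$, a coefficient $a_0\in C^{1-}$, and a $C^2$ function $\phi_0$ on a neighborhood $V$ of $\overline N\cup(\R^n\setminus U)$, with the following properties.
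\begin{enumerate}[(i)]
\item The sets $N$ and $U\setminus\overline N$ are connected. The matrix $a_0$ is smooth near $\overline U$ and equals $I$ on a ball $B_*\Subset U\setminus\overline V$ centered at $0$.
\item $L_{a_0}\phi_0=L_{a_0}^*\phi_0=0$ in $V$, and $\phi_0=0$ for large $|x|$.
\item In $N$ we have $\nabla\phi_0\ne0$ and $D^2\phi_0\neq0$, and no open piece of $\{\phi_0=0\}$ lies in a hyperplane.
\item The solution of $L_{a_0}u=0$ in $\R^n$ with $u-x_1x_2\to0$ at infinity is not affine on $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a solution that ends.} We work on $\T^{n-1}\times\R$, where $\T=\R/2\pi\mathbb Z$, with coordinates $(\theta,t)$. Fix a large odd integer $k_0$. For $k\ge k_0$ let
\[
\lambda_k=k^6,\qquad\tau_k=\frac1{k\log^2k},\qquad A_k=\frac{\lambda_k\tau_k}k=\frac{k^4}{\log^2k}.
\]
Put $t_{k_0}=0$, $t_{k+1}=t_k+\tau_k$, $I_k=[t_k,t_{k+1}]$ and $T=\lim t_k$. Then $T\to0$ as $k_0\to\infty$. Take $0\le\mu\in C_c^\infty(\frac13,\frac23)$ with integral $1$, and define $\Phi_k$ by $\Phi_{k_0}(0)=0$ and
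\[
\Phi_k'(t)=\lambda_k\Big(1+\frac{20}k\mu\Big(\frac{t-t_k}{\tau_k}\Big)\Big),\qquad\Phi_{k+1}(t_k)=\Phi_k(t_k)+10A_k.
\]
Since $0<(\lambda_{k+1}-\lambda_k)\tau_k\le7A_k$, we have $\Phi_{k+1}-\Phi_k\ge10A_k$ on the first third of $I_k$, and $\Phi_k-\Phi_{k+1}\ge3A_k$ on the last third.

Let $w_k=e^{-\Phi_k(t)}\cos(\lambda_k\theta_{i(k)})$, where $i(k)=1$ for odd $k$ and $i(k)=2$ for even $k$. Define $w=w_{k_0}$ for $t\le0$, $w=0$ for $t\ge T$, and
\[
w=\chi_k^-w_k+\chi_k^+w_{k+1}\quad\text{for }t\in I_k.
\]
Here $\chi_k^\pm$ are rescalings of fixed cutoffs: $\chi_k^+$ rises from $0$ to $1$ inside the first third, and $\chi_k^-$ falls from $1$ to $0$ inside the last third. Since $\Phi_k(t_k)\ge A_{k-1}$ for $k>k_0$, the function $w$ is $C^1$.

We define a symmetric matrix $\gamma$ with $\Div(\gamma\nabla w)=0$, taking $\gamma=I$ for $t\notin(0,T)$. On the middle third of $I_k$, replace the diagonal entry of $I$ belonging to $\theta_{i(k)}$ by $(\Phi_k'^2-\Phi_k'')/\lambda_k^2$. Both $w_k$ and $w_{k+1}$ then solve the equation there.

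On the outer thirds both functions are harmonic, and only the smaller one is cut off. Integration in its angular variable gives $\Delta w=\Div Z$, with $Z$ supported where the cutoff varies. The larger function $w_j$ satisfies $|\nabla w_j|=\lambda_je^{-\Phi_j}$, so $\xi=\nabla w$ does not vanish. Put
\[
\gamma=I-\frac{Z\otimes\xi+\xi\otimes Z}{|\xi|^2}+\frac{(Z\cdot\xi)\,\xi\otimes\xi}{|\xi|^4}.
\]
Then $\gamma\nabla w=\nabla w-Z$, and $\|\gamma-I\|_{C^1}\le k^Ce^{-3A_k}$ on these thirds.

Altogether $\|\gamma-I\|_{C^\alpha}\le Ck^{-1}\tau_k^{-\alpha}$ on $\T^{n-1}\times I_k$, and $\gamma=I$ near the endpoints of $I_k$. Hence $\gamma\in C^{1-}$, and $\|\gamma-I\|_{C^{1/2}}\to0$ as $k_0\to\infty$.

\emph{Step 2: harmonic coordinates.} Choose an embedding $\iota:\T^{n-1}\to\R^n$ that maps no subtorus $\{\theta_1=\mathrm{const}\}$ into a hyperplane. This is an open condition, and it holds after a generic small perturbation of any embedding. To see this, follow $n+2$ distinct points of the subtorus as $\theta_1$ varies, and note that the configurations of $n+2$ points lying in a hyperplane have codimension two. By approximation, we may take $\iota$ and an outward transversal field $\nu$ to be trigonometric polynomials.

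Let $X$ be the harmonic map on the flat cylinder with $X=\iota$ and $\p_tX=\nu$ at $t=0$. For small $s>0$ it embeds $\{|t|\le4s\}$, and each slice retains the condition above. Place the origin in the region enclosed by the image. Solve
\[
\Div(\gamma\nabla y)=0\ \text{ for }|t|<4s,\qquad y=X\ \text{ for }|t|=4s.
\]
By the Schauder estimates in divergence form, $Dy\in C^{1-}$ and $y\to X$ in $C^1$ as $k_0\to\infty$. So for large $k_0$, the map $y$ is an embedding and $T<s$.

The matrix $\widetilde\gamma=(Dy\,\gamma\,Dy^T/|\det Dy|)\circ y^{-1}$ is $C^{1-}$. It is divergence free, because the new coordinate functions are solutions. It follows that the weak solution $\phi_0=w\circ y^{-1}$ of $\Div(\widetilde\gamma\nabla\phi_0)=0$ satisfies $L_{\widetilde\gamma}^*\phi_0=0$. It also follows that classical solutions of $L_{\widetilde\gamma}u=0$ are weak solutions of the divergence equation. Solving the Dirichlet problem for $L_{\widetilde\gamma}$ on small balls and using uniqueness, we get $\phi_0\in C^2$ and $L_{\widetilde\gamma}\phi_0=0$.

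Interpolate between $\widetilde\gamma$ and $I$ with a cutoff independent of $k_0$, obtaining $a_0$ with $a_0=\widetilde\gamma$ on $y(\{|t|\le3s\})$. Let $U$ be the inside of $y(\{t=-s\})$, let $V$ be the outside of $y(\{t=-3s\})$, and let $N=y(\{-2s<t<-s\})$. Extend $\phi_0$ outward by zero. This gives (i) and (ii).

In $N$, the map $y$ is real analytic with second derivatives bounded uniformly in $k_0$, and $w=e^{-\lambda t}\cos\lambda\theta_1$ with $\lambda=\lambda_{k_0}$ large. So $\nabla\phi_0$ and $D^2\phi_0$ do not vanish. If an open piece of a nodal sheet lay in a hyperplane, the whole sheet would, contrary to the choice of $\iota$. This proves (iii).

Finally, $a_0$ converges uniformly to a smooth coefficient as $k_0\to\infty$. By \eqref{eq:abp}, the solutions in (iv) converge as well. By unique continuation their limit is not affine on any open set, so (iv) holds for large $k_0$.
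\end{proof}

We fix these objects, and a function $\chi_2\in C_c^\infty(U)$ equal to $1$ near $U\setminus N$. The next lemma shows that it is enough to match $\phi_0$ approximately.

\begin{lemma}\label{lem:correct}
There is $\eps_0>0$ with the following property. Let $\cL_{a_0}z=0$ in $N$ and $\|z\|_{L^2(N)}<\eps_0$. Put $\phi=\phi_0-\chi_2z$ and $e=\cL_{a_0}\phi\in C_c^\infty(N)$. In case \textup{(A)}, assume that $e$ is orthogonal to affine functions. Then there is $h\in C_c^\infty(N;\cS)$ with $a_0+h>0$ and $\cL_{a_0+h}\phi=0$ in $N$.
\end{lemma}

\begin{proof}
It suffices to consider a sequence $z_j\to0$ in $L^2(N)$ and to find corrections $h_j\to0$ uniformly. By interior estimates, $\phi_j\to\phi_0$ in $C^\infty(N)$ and $e_j\to0$ in $C_c^\infty(N)$. Case (D) follows at once from \eqref{eq:absorb}.

In case (A) we need $e_j=\p_{kl}E_j^{kl}$ with $E_j/\phi_j$ smooth and small. Split $e_j$ by a partition of unity subordinate to small boxes. Since $N$ is connected, the affine moments of the pieces can be passed along chains of overlapping boxes, using fixed test functions in the overlaps, until they cancel. We may therefore assume that $e_j$ is supported in one box $B\Subset N$. If $\phi_0\ne0$ on $\overline B$, then \eqref{eq:divdiv} applies.

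The other boxes can be chosen so that, after a rigid motion, $B=B'\times(-r,r)$, $\p_n\phi_0\neq0$ on $\overline B$, and the zero set of $\phi_0$ is a graph $x_n=\zeta(x')$ with $|\zeta|<r/4$. The zero set of $\phi_j$ is then a graph $\zeta_j\to\zeta$. For $g_j\in C_c^\infty(B')$, solve
\[
\p_n^2H_j=e_j,\qquad H_j=0\ \text{ and }\ \p_nH_j=g_j\ \text{ on }\{x_n=\zeta_j\}.
\]
Take $\chi=\chi(x_n)\in C_c^\infty(-r,r)$ equal to $1$ on $[-r/2,r/2]$. Then $e_j-\p_n^2(\chi H_j)=e_j^++e_j^-$, with $e_j^\pm$ compactly supported in $B\cap\{\pm x_n>r/3\}$. For affine $A$,
\[
\int e_j^+A=\int_{\{x_n>\zeta_j\}}e_jA+\int_{B'}g_j(x')A(x',\zeta_j(x'))\,dx'.
\]
By Proposition~\ref{prop:layer}(iii), the functions $1,x_1,\dots,x_{n-1},\zeta$ are linearly independent on $B'$. So we can choose $g_j\to0$, in a fixed space of dimension $n+1$, such that all these integrals vanish. The same integrals then vanish for $e_j^-$, and \eqref{eq:divdiv} applies to both $e_j^\pm$. The remaining quotient $\chi H_j/\phi_j$ is smooth and tends to zero, because $H_j$ vanishes on the graph.
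\end{proof}

\section{Screening of multipoles}\label{sec:screen}

\begin{proposition}[Screening]\label{prop:screen}
Consider either case \textup{(D)} or \textup{(A)}. Let $a$ be a coefficient with $\supp(a-I)\subset B_{r_0}$, and let $r_1>r_0$. Let $\phi\not\equiv0$ be harmonic for $|x|>r_0$, with $\phi=O(|x|^{2-n-d})$ at infinity. Then there are a coefficient $a'$, with the same singular points as $a$, and a function $z$ on $\R^n$ such that:
\begin{enumerate}[(i)]
\item $a'=a$ in $B_{r_1}$, and $z$ is a regular solution of $\cL_az=0$ there;
\item $\phi+z$ is a regular solution of $\cL_{a'}(\phi+z)=0$ for $|x|>r_0$, and it vanishes for large $|x|$;
\item some regular solution of $L_{a'}u=0$ in $\R^n$ is not affine on $\{r_0<|x|<r_1\}$.
\end{enumerate}
\end{proposition}

If $\phi$ is generated by sources or singularities in $B_{r_0}$, then by (i) the field $\phi+z$ has exactly the same ones.

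\subsection{The defect of a field}

A \emph{multipole of degree $m$} is a function $P(x)|x|^{2-n-2m}$, where $P$ is a homogeneous harmonic polynomial of degree $m$. These form a space $\cM_m$. Let $\cM$ consist of finite sums of multipoles, of any degrees in case (D) and of degrees at least $2$ in case (A).

A \emph{filling} is a coefficient $b$ equal to $a_0$ outside a compact subset of $B_*$. In case (D), let $\cG_b$ be the inverse of $L_b$ in $U$ with zero Dirichlet values. It extends to a bounded operator $L^n(U)\to L^\infty(U)$. In case (A), let $\cG_b$ be the transposed operator. In both cases $\cG_bg$ is a regular solution of $\cL_bz=g$ for the smooth sources $g$ used below.

Take a smooth cutoff $\chi_1$ supported in $V$ and equal to $1$ near $\overline N\cup(\R^n\setminus U)$, and put
\[
f_0=\cL_{a_0}(\chi_1\phi_0)\in C_c^\infty(U\setminus\overline N).
\]
In case (A), $f_0$ is orthogonal to affine functions, because $\chi_1\phi_0$ has compact support.

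Suppose that $b=I$ and $\phi$ is harmonic on an annulus about $0$ in $B_*$. Let $\chi$ be a cutoff that falls from $1$ to $0$ across this annulus. Define the \emph{defect}
\[
\dd(b,\phi)=\big\|\cG_b([\Delta,\chi]\phi+f_0)\big\|_{L^2(N)}.
\]
It does not depend on $\chi$, since $\cG_b\cL_b\psi=\psi$ for $\psi\in C_c^\infty(B_*)$.

Let $\cK$ be the set of $\sigma\in\cM$ such that $\dd(b,s\sigma)<\eps_0$ for some $s\ne0$ and some filling $b$ that is smooth in $B_*$ and equal to $I$ on a ball about $0$. The annulus is taken in that ball. The set $\cK$ is invariant under nonzero scalar multiples, and it is open in each finite-dimensional subspace of $\cM$.

\begin{lemma}\label{lem:insert}
Let $\sigma'\in\cK$, with associated $b$ and $s$. Let $a_j$ be coefficients with common ellipticity bounds, equal to $I$ outside $B_{r_j}$, where $r_j\to0$. Let $\phi_j$ be harmonic for $|x|>r_j$, with $\phi_j\to\sigma'$ locally uniformly in $\R^n\setminus\{0\}$. Put $b_j=b+a_j-I$.
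\begin{enumerate}[(i)]
\item For large $j$ we have $\dd(b_j,s\phi_j)<\eps_0$.
\item Suppose also that $a_j$ is smooth and equal to $I$ near $0$, that $\cL_{a_j}\phi_j=0$ in $\R^n\setminus\{0\}$, and that $\phi_j-s_j\sigma$ is harmonic near $0$, where $s_j\ne0$ and $\sigma\in\cM$. Then $\sigma\in\cK$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $r>0$. In case (D), let $g$ vanish on $B_r$. Then $u=\cG_bg$ is harmonic there, and the ABP estimate gives
\[
\|\cG_{b_j}g-u\|_{L^\infty}\le C\|(a_j-I):D^2u\|_{L^n}\le Cr_j\|g\|_{L^2}.
\]
So $\cG_{b_j}\to\cG_b$ in norm as operators on $L^2(U\setminus B_r)$. By transposition the same holds in case (A). This proves (i).

For (ii), let $\chi'$ be a cutoff about $0$ with sufficiently small support. Then $\chi\phi_j-\chi's_j\sigma\in C_c^\infty(B_*)$, and its image under $\cL_{b_j}$ is $[\Delta,\chi]\phi_j-[\Delta,\chi']s_j\sigma$. Therefore $\dd(b_j,ss_j\sigma)=\dd(b_j,s\phi_j)$.
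\end{proof}

\subsection{Multipoles of high degree}

\begin{lemma}\label{lem:high}
The set $\cK$ is not empty. If $m\ge d$, and $\cK$ contains either a nonzero element of $\cM_m$ or a sum of multipoles of degrees less than $m$, then $\cM_m\setminus\{0\}\subset\cK$.
\end{lemma}

\begin{proof}
The first claim is the classical duality argument for Runge approximation. Write $\cG=\cG_{a_0}$. Let $g\in L^2(N)$ be orthogonal to $\cG[\Delta,\chi]\sigma$ for all $\sigma\in\cM$, and put $z=\cG^Tg$. Then $z$ is harmonic in $B_*$. By Green's formula, its homogeneous Taylor terms at $0$ vanish in every degree allowed in $\cM$. So in $B_*$ the function $z$ is zero in case (D) and affine in case (A). By unique continuation for smooth coefficients, the same holds in $U\setminus\overline N$. Hence $\int g\,\cG f_0=\int zf_0=0$. It follows that $\inf_{\sigma\in\cM}\dd(a_0,\sigma)=0$.

Now fix $0\neq\sigma\in\cM_m$. We claim that
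\begin{equation}\label{eq:rule}
\sigma+\sum_{k\le m}\tau_k\in\cK\ \Longrightarrow\ \sigma\in\cK
\end{equation}
for $\tau_k\in\cM_k\cap\cM$, provided that $\tau_m$ is small in terms of $\sigma$ alone.

Take a ball $B\Subset B_1\setminus\{0\}$ on whose closure $\sigma\ne0$. By homogeneity, $D^2\sigma\ne0$ there too. Harmonic polynomials restrict injectively to $B$. We can thus choose sources in $C_c^\infty(B)$, depending linearly on $\tau_k$, whose Newtonian potentials satisfy $N_k=\tau_k+O(|x|^{1-n-m})$ at infinity. In case (A), these sources are orthogonal to affine functions. If $\tau_m$ and $r$ are small, then by \eqref{eq:absorb} the function
\[
\phi^r=\sigma+\sum_{k\le m}r^{m-k}N_k
\]
solves $\cL_{I+h}\phi^r=0$ away from $0$, for some $h\in C_c^\infty(B;\cS)$ with $|h|\le\frac12$. As $r\to0$, we have $r^{2-n-m}\phi^r(x/r)\to\sigma+\sum\tau_k$. Lemma~\ref{lem:insert}(ii) gives \eqref{eq:rule}.

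By \eqref{eq:rule}, the open set $\cK\cap(\cM_m\setminus\{0\})$ is also closed in the connected set $\cM_m\setminus\{0\}$. This settles the first alternative. If $\sigma_0\in\cK$ involves only degrees less than $m$, then $\sigma+\eps^{-1}\sigma_0\in\cK$ for small $\eps\ne0$, and \eqref{eq:rule} applies with $\tau_m=0$.
\end{proof}

\subsection{Multipoles of the lowest degree}

To reach degree $d$, we build a medium that transmits a chosen multipole of high degree better than one of degree $d$. It has strong radial diffusion near the hyperplane $x_n=0$, which has little effect on fields that are odd in $x_n$.

\begin{lemma}\label{lem:low}
The set $\cK$ contains a nonzero element of $\cM_d$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:high}, there is an even $m\ge4$ such that $\sigma'=P|x|^{2-n-2m}\in\cK$, where $P=\operatorname{Im}(x_1+ix_2)^m$. Let $W=\{0<\arg(x_1+ix_2)<\pi/m\}$. Call a function \emph{alternating} if it is odd under reflection in each of the $m$ hyperplanes forming $\{P=0\}$. One of these is $\{x_1=0\}$.

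If $u$ is harmonic in $B_1$, alternating, and positive in $W\cap B_1$, then
\begin{equation}\label{eq:positive}
u=c_u\big(P+O(|x|^{m+1})\big)\ \text{ in }B_{3/4},\qquad c_u>0,
\end{equation}
with an implied constant independent of $u$. Indeed, the coefficient $c_u$ of $P$ is a fixed positive multiple of $\int_{\p B_{7/8}}|u||P|$. For $|x|\le\frac34$, the alternating part of the Poisson kernel of $B_{7/8}$ is smooth in the boundary variable and vanishes on $\{P=0\}$, so it is bounded by $C|P|$. Thus $|u|\le Cc_u$ in $B_{3/4}$, and \eqref{eq:positive} follows.

\emph{Step 1: the medium.} Write $x=r\omega$ with $|\omega|=1$. Let $K(\omega)=\eps^{-3/2}\beta(\omega_n/\eps)$, where $\beta\in C_c^\infty(-1,1)$ is even, $0\le\beta\le1$ and $\beta(0)=1$. For large $R$, take $\xi_R\in C_c^\infty(1,2R)$ with $0\le\xi_R\le1$ and $\xi_R=1$ on $[2,R]$. Put
\[
a_R=I+\xi_R(r)K(\omega)\,\omega\otimes\omega,\qquad L_{a_R}=\Delta+\xi_RK\p_r^2.
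\]
The homogeneous functions
\[
S_1=x_n^{1/2}|x|^{1-n}\ \text{ in }\{x_n>0\},\qquad S_2=x_1x_n^{1/2}\ \text{ in }\{x_1>0,\ x_n>0\}
\]
satisfy $\Delta S_i=-S_i/(4x_n^2)$. Since $K\omega_n^2\le\eps^{1/2}$, we have $L_{a_R}S_i\le0$ for small $\eps$.

Fix a spherical cap $\Sigma\Subset W\cap\mathbb S^{n-1}$ whose center $\omega_*$ lies on $\{\omega_n=0\}$. By the Rayleigh quotient, the first Dirichlet eigenvalue of $-\Delta_{\mathbb S^{n-1}}g=\mu Kg$ on $\Sigma$ is $O(\eps^{1/2})$. Let $g>0$ be its eigenfunction. For $2<r<R$,
\[
L_{a_R}(\varphi(r)g)=\Big(\varphi''+\frac{n-1}r\varphi'\Big)g+K\Big(\varphi''-\frac\mu{r^2}\varphi\Big)g.
\]
Hence, once $\mu\le\frac5{16}$, the functions
\begin{equation}\label{eq:sub}
(r^{2-n}-R^{2-n})g\qquad\text{and}\qquad(r-2)^{5/4}g
\end{equation}
are subsolutions in $\{2<r<R,\ \omega\in\Sigma\}$. We now fix $\eps$. All constants below are independent of $R$.

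\emph{Step 2: two fields.} Let $G$ be the Green function of $a_R$. Put $\mathsf G(x,y)=G(x,y)$ in case (D) and $\mathsf G(x,y)=G(y,x)$ in case (A). Write $G_W$ and $\mathsf G_W$ for the signed sums over the reflection group of $W$. They are alternating in each variable and positive on $W\times W$.

For a reflection $\iota$ preserving $a_R$, let $H(x,y)$ be the part of $G(x,y)-\Gamma(x-y)$ that is odd under $\iota$ in $x$, or equivalently in $y$. We claim that $|H|\le C$ on $B_{1/2}\times B_{1/2}$. Fix $y\in B_{1/2}$ and put $M=\max_{\p B_1}|H(\cdot,y)|$. The maximum principle for the odd part of $G(\cdot,y)$ outside $B_{3/4}$ gives $M\le\max_{\p B_{3/4}}|H(\cdot,y)|+C$. Since $H(\cdot,y)$ is odd and harmonic in $B_1$, the last maximum is at most $\vartheta M$, with $\vartheta=\vartheta(n)<1$. This proves the claim. As $H$ is harmonic in each variable, its derivatives are bounded on smaller balls.

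The first field is
\[
\phi^{(1)}=\p_{y_n}\mathsf G(\cdot,0)\ \text{ in case (D)},\qquad\phi^{(1)}=\p_{y_1}\p_{y_n}\mathsf G(\cdot,0)\ \text{ in case (A)}.
\]
In $B_{3/8}$ it equals $\sigma$ plus a uniformly bounded harmonic function. Here $\sigma\in\cM_d$ is a nonzero multiple of $x_n|x|^{-n}$ or of $x_1x_n|x|^{-n-2}$, respectively.

Choose a ball $B\Subset W\cap\{x_n>0\}\cap B_{1/4}$ and $e\in C_c^\infty(B)$, orthogonal to affine functions, with $\int eP=1$. The second field is
\[
\phi^{(2)}(x)=\int\mathsf G_W(x,\varrho y)\,e(y)\,dy,
\]
where $\varrho>0$ is small and fixed. Applying \eqref{eq:positive} in the second variable gives
\begin{equation}\label{eq:phi2}
\phi^{(2)}(x)\ge c\,\mathsf G_W(x,\omega_*/4)>0\qquad\text{for }x\in W,\ |x|\ge1.
\end{equation}
For small $\varrho$, both $|\phi^{(1)}|$ and $|D^2\phi^{(1)}|$ are at least $1$ on $\varrho B$ and its reflections, because these sets avoid $\{x_1x_n=0\}$. Moreover $\phi^{(2)}$ is uniformly bounded in $C^2(B_{1/4})$. So, for a small fixed $\kappa>0$, formula \eqref{eq:absorb} gives a smooth $h$, supported in those balls and with $|h|\le\frac12$, such that
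\[
\phi=\phi^{(1)}+\kappa\phi^{(2)}\quad\text{solves}\quad\cL_{a_R+h}\phi=0\ \text{ in }\R^n\setminus\{0\}.
\]
The difference $\phi-\sigma$ is harmonic near $0$.

\emph{Step 3: the second field dominates.} We show that
\begin{equation}\label{eq:dominate}
\max_{|x|=3R}|\phi^{(1)}|\le CR^{-1/4}\phi^{(2)}(3R\omega_*).
\end{equation}
In case (D), $\phi^{(1)}$ is odd in $x_n$. Comparison with $S_1$ outside $B_{1/4}$ bounds the left side by $CR^{3/2-n}$. Comparison with the Green function of a small ball, followed by Harnack's inequality, gives $G_W(\cdot,\omega_*/4)\ge c$ on $2\Sigma$. The first subsolution in \eqref{eq:sub} then gives the lower bound $cR^{2-n}$ at $R\omega_*/2$, and Harnack's inequality carries it to $3R\omega_*$. Now use \eqref{eq:phi2}.

In case (A), let $|y|=3R$. Estimate \eqref{eq:abp} for $G(\cdot,y)-\Gamma(\cdot-y)$ shows that $G(\cdot,y)\le CR^{2-n}$ in $B_{11R/4}$. Let $u$ be the part of $G(\cdot,y)$ that is odd in both $x_1$ and $x_n$. It is harmonic for $2R<|x|<3R$. On the part of $\p B_{5R/2}$ where $x_1,x_n>0$, we therefore have
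\[
|u|\le CR^{-n}x_1x_n\le CR^{1/2-n}S_2.
\]
By comparison, $|u|\le CR^{1/2-n}$ in $B_1$, and so $|\phi^{(1)}(y)|\le CR^{1/2-n}$. On the other hand, $G_W(\cdot,3R\omega_*)\ge cR^{2-n}$ on $R\Sigma$, by the same local comparison and Harnack's inequality. The second subsolution in \eqref{eq:sub} gives the lower bound $cR^{3/4-n}$ at $3\omega_*$, and hence at $\omega_*/4$. Again \eqref{eq:phi2} yields \eqref{eq:dominate}.

Finally, apply \eqref{eq:positive} to the Kelvin transform of $\phi^{(2)}(2R\,\cdot)$. Together with \eqref{eq:dominate}, this gives $c_R>0$ such that
\[
c_R^{-1}\phi(Rx)=\sigma'(x)+O(|x|^{1-n-m})+O(R^{-1/4})\qquad\text{for }|x|\ge3.
\]
If $R=R_j$ grows fast enough, then $j^{m+n-2}c_R^{-1}\phi(jRx)\to\sigma'$ locally uniformly away from $0$. Lemma~\ref{lem:insert}(ii) shows that $\sigma\in\cK$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:screen}]
The leading term of $\phi$ at infinity is a nonzero multipole $\sigma$ of degree $m\ge d$. By Lemmas~\ref{lem:high} and~\ref{lem:low}, $\sigma\in\cK$. Apply Lemma~\ref{lem:insert}(i) to $a_j=a(j\,\cdot)$ and $\phi_j=j^{m+n-2}\phi(j\,\cdot)$. For large $j$, put
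\[
g=s[\Delta,\chi]\phi_j+f_0,\qquad z_j=\cG_{b_j}g,\qquad\Psi=s\chi\phi_j+\chi_1\phi_0-\chi_2z_j.
\]
Then $\|z_j\|_{L^2(N)}<\eps_0$, and $\Psi$ vanishes for large $|x|$. For $|x|>r_0/j$ we have $\cL_{b_j}\Psi=e$, where $e=g-\cL_{b_j}(\chi_2z_j)$ is supported in $N$.

In case (A), $g$ is orthogonal to affine functions because $\phi_j=O(|x|^{-n})$. So is $L_{b_j}^*(\chi_2z_j)$, and hence so is $e$. In both cases, Lemma~\ref{lem:correct} removes $e$ by a correction $h$ in $N$. Undoing the dilation and the normalization gives (i) and (ii).

Let $u$ solve $L_{b_j+h}u=0$ in $\R^n$ with $u-x_1x_2\to0$. Suppose that $u$ is affine on $\{r_0<j|x|<r_1\}$. By unique continuation outward and the maximum principle inward, it is affine on $U$. It then solves $L_{a_0}u=0$ as well, contradicting Proposition~\ref{prop:layer}(iv). This proves (iii).
\end{proof}

\section{The inverse problem}\label{sec:ip}

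\subsection{The fully nonlinear equation}

Let $\cS_0$ be the space of trace-free symmetric matrices. For a coefficient $a\in C^{1-}$ equal to $I$ near $0$, let $\cN(a)$ be the space of $P\in\cS_0$ for which
\begin{equation}\label{eq:quad}
L_a^*v_P=P:D^2\delta_0
\end{equation}
has a compactly supported solution, regular away from $0$. For such $P$,
\begin{equation}\label{eq:identity}
P:D^2u(0)=\int v_P\,L_au
\end{equation}
whenever $u$ is $C^2$ near $\supp v_P$ and harmonic near $0$.

For every $P\in\cS_0$, equation \eqref{eq:quad} has a solution that is $O(|x|^{-n})$ at infinity: cut off the multipole $-P:D^2\Gamma$ near $0$ and correct it by Lemma~\ref{lem:wp}(iv). By Proposition~\ref{prop:screen}, we can therefore add any given $P$ to $\cN(a)$ by changing $a$ far away. We always take $r_0$ so large that $B_{r_0}$ contains the compact supports already obtained. Then no element of $\cN(a)$ is lost.

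\begin{lemma}\label{lem:line}
There is such a coefficient $a$ for which $\cN(a)$ has codimension one in $\cS_0$.
\end{lemma}

\begin{proof}
We have $\cN(I)=\{0\}$. It suffices to show that if the codimension is at least two, then $\cN(a)$ can be enlarged while remaining proper. Take $P_1,P_2$ independent modulo $\cN(a)$, and add $P_1$ as above, obtaining $a'$. If $P_2\notin\cN(a')$, we are done.

Otherwise, let $v_1,v_2$ be the compactly supported solutions belonging to $P_1,P_2$. They are harmonic on $\mathcal A=\{r_0<|x|<r_1\}$. They are linearly independent there, since a combination vanishing on $\mathcal A$ could be cut off to give an element of $\cN(a)$. Let $u$ be as in Proposition~\ref{prop:screen}(iii), and put $q=v_2/v_1$. Choose a ball $B\Subset\mathcal A$ on which $v_1$, $\nabla q$ and $D^2u$ do not vanish.

There is $E\in C_c^\infty(B;\cS)$ with $\p_{ij}E^{ij}=0$ and $\int qE:D^2u\neq0$. If not, testing with the symmetric parts of $e_i\otimes(\p_k\xi\,e_j-\p_j\xi\,e_k)$, for $\xi\in C_c^\infty(B)$, would give $\p_kq\,\p_{ij}u=\p_jq\,\p_{ik}u$. Then $D^2u$ would have rank one, which is impossible for a harmonic function.

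Put $a_t=a'+tE/v_1$. Then $\cN(a_t)$ still contains $\cN(a)$ and $P_1$. Let $u_t$ solve $L_{a_t}u_t=0$ with $u_t-u\to0$ at infinity. As $t\to0$ we have $u_t\to u$ in $C^2_{\rm loc}$. By \eqref{eq:identity} for $a'$,
\[
P_2:D^2u_t(0)=-t\int qE:D^2u_t\ne0
\]
for small $t\ne0$. Hence $P_2\notin\cN(a_t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $a$ from Lemma~\ref{lem:line}, and let $Q\in\cS_0$ be a unit normal to $\cN(a)$. Apply Proposition~\ref{prop:screen} once more, to $Q$ and with $r_1=6r_0$, and call the new coefficient $a$ again. The fields $v_P$ with $P\perp Q$ are supported in $B_{r_0}$. The field $v=v_Q$ has compact support and is harmonic on $\mathcal A=\{r_0<|x|<6r_0\}$. It is not identically zero there, since $Q$ did not belong to the previous space $\cN(a)$. After a dilation and a choice of origin, we may assume that $\Omega$ contains $\overline B_{6r_0}$, $\supp v$ and $\supp(a-I)$.

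\emph{Step 1: the equation.} Write $\langle M\rangle=\sqrt{1+|M|^2}$. Take $0\le\zeta\in C_c^\infty(\mathcal A)$ equal to $1$ on $\mathcal R=\{2r_0<|x|<4r_0\}$. Let $(\beta_j)_{j\ge0}$ be a smooth dyadic partition of unity on $[1,\infty)$, with $\supp\beta_j\subset[2^{j-1},2^{j+1}]$ and $|\beta_j'|\le C2^{-j}$. Let $a_j$ be the mollification of $a$ at scale $\eps4^{-j}$. Define
\[
F(x,M)=\sum_{j\ge0}\beta_j(\langle M\rangle)\,a_j(x):M-\eta\,\zeta(x)v(x)\langle M\rangle.
\]
We choose $\eta>0$ small first, and then $0<\eps\le\eta^4$ small. The function $F$ is smooth, and it equals $\tr M$ for $x$ near $0$ and near $\p\Omega$. The $a_j$ are bounded in each $C^\alpha$, which gives Assumption~\ref{ass}(ii).

Since $a\in C^{3/4}$, we have $\|a-a_j\|_{L^\infty}\le C\eps^{1/2}2^{-j}$ and $\|a-a_j\|_{C^{1/2}}\le C\eps^{1/4}$. So $R(x,M):=a(x):M-F(x,M)$ satisfies
\begin{equation}\label{eq:R}
\begin{gathered}
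|R-\eta\zeta v\langle M\rangle|\le C\eps^{1/2},\qquad|D_MR|\le C\eta,\\
|R(x,M)-R(y,M)|\le C\eta|x-y|^{1/2}\langle M\rangle.
\end{gathered}
\end{equation}
In particular, $F$ is uniformly elliptic.

Given $\varphi$, map $u$ to the solution of $L_a\widetilde u=R(x,D^2u)$ with $\widetilde u|_{\p\Omega}=\varphi$. By \eqref{eq:R},
\[
\|R(\cdot,D^2u)\|_{C^{1/2}}\le C\eta\,(1+\|u\|_{C^{2,1/2}}).
\]
For $\eta$ small independently of $\varphi$, this map preserves a large closed ball of $C^{2,1/2}(\overline\Omega)$ and is a contraction in the $W^{2,2}$ metric. The ball is complete in that metric, so there is a fixed point. It is smooth because $F$ is smooth \cite[Lemma~17.16]{GT}, and smooth up to the boundary because it is harmonic near $\p\Omega$. This proves (i).

\emph{Step 2: the Hessian at the origin.} Let $u=u_\varphi$, and put
\[
H=\langle D^2u\rangle,\qquad J=\int\zeta v^2H\ge c>0,\qquad t=Q:D^2u(0).
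\]
From now on, constants may depend on $\eta$ but not on $\varphi$ or $\eps$. By \eqref{eq:identity} and \eqref{eq:R}, and because $\zeta v_P=0$ for $P\perp Q$,
\begin{equation}\label{eq:origin}
t=\eta J+O(\eps^{1/2}),\qquad D^2u(0)=tQ+O(\eps^{1/2}).
\end{equation}
For small $\eps$, it follows that $t\ge\eta J/2\ge c>0$.

\emph{Step 3: the number $t$ controls the solution.} In $\mathcal R$ the equation is $\Delta u=\eta vH$. Apply the weighted interior Schauder estimate \cite[Theorem~4.8]{GT} to $u$ minus an affine function, and absorb the terms that carry the factor $\eta$. This gives
\begin{equation}\label{eq:schauder}
r^{1/2}[D^2u]_{C^{1/2}(B(x,r))}\le C\sup_{B(x,2r)}H\qquad\text{if }B(x,2r)\subset\mathcal R.
\end{equation}
The vanishing order of the harmonic function $v$ is bounded on $\overline{\mathcal R}$. So there is $k$ such that $\int_{B(x,r)}v^2\ge cr^k$ for all balls in $\mathcal R$.

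Let $x_0$ maximize $\operatorname{dist}(x,\p\mathcal R)^kH(x)$ over $\mathcal R$, and let $s=\operatorname{dist}(x_0,\p\mathcal R)$. Then $H\le2^kH(x_0)$ on $B(x_0,s/2)$. By \eqref{eq:schauder}, $H\ge H(x_0)/2$ on $B(x_0,cs)$. Therefore
\[
s^kH(x_0)\le CJ\le Ct.
\]
In particular, $|D^2u|\le Ct$ near $\p B_{3r_0}$. Hence $|u-A|\le Ct$ on this sphere, for some affine $A$. The function $u-A$ solves a uniformly elliptic linear equation with bounded right side $-F(x,0)$. Since $t\ge c$, the maximum principle gives $|u-A|\le Ct$ in $B_{3r_0}$. As $u$ is harmonic in a fixed ball about $0$,
\[
|D^2u(x)-D^2u(0)|\le Ct|x|\qquad\text{near }0.
\]
By \eqref{eq:origin}, we can choose $\eps$ and a ball $D$ about $0$, independently of $\varphi$, so that $|D^2u-tQ|<\delta t$ in $D$. Replacing $F(x,M)$ by $\lambda F(x,M/\lambda)$ multiplies all solutions by $\lambda$, and for large $\lambda$ we obtain $t\ge1$. This proves (ii).

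For the last assertion, each $u_\varphi$ also solves $\widetilde F(x,D^2u)=0$, and classical solutions are unique.
\end{proof}

\subsection{The linear equation}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Choose distinct points $p_1,\dots,p_{n+2}$ that affinely span $\R^n$, and disjoint balls $O_j$ centered at them. Start with the coefficient equal to $I$ outside these balls and to $I+\kappa(r)\,\omega\otimes\omega$ in $O_j$, where $x-p_j=r\omega$. Here $\kappa\ge0$ is smooth, equals $2n-3$ near $r=0$, and vanishes in the outer half of $O_j$. All later changes are made outside these balls.

\emph{Step 1: singular solutions with compact support.} For $c\in\R^{n+2}$, Lemma~\ref{lem:wp} gives a unique continuous function $w_c$ with the following properties: it tends to $0$ at infinity, it solves $L_aw_c=0$ away from the $p_j$, and $w_c-c_j|x-p_j|^{1/2}$ is regular near $p_j$. It depends linearly on $c$. Let $\mathcal E$ be the space of $c$ for which $w_c$ has compact support.

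If $\mathcal E$ has codimension at least two, then $w_c=O(|x|^{1-n})$ for some $c\notin\mathcal E$, since this decay is one linear condition. Case (D) of Proposition~\ref{prop:screen} then enlarges $\mathcal E$. After finitely many steps, we may assume that the codimension is at most one.

No coordinate vector $e_j$ lies in $\mathcal E$. Otherwise the maximum principle would place $w_{e_j}$ between $0$ and $w_{e_j}(p_j)$, and the strong maximum principle in $\R^n\setminus\{p_j\}$ would give $w_{e_j}=0$. Thus
\[
\mathcal E=\Big\{c:\ \sum_jm_jc_j=0\Big\},\qquad\text{with all }m_j\ne0.
\]
We now fix this coefficient $a$ and its functions $w_c$.

\emph{Step 2: a compatibility condition.} Write $cz=(c_jz_j)_j$ for $z\in\R^{n+2}$, and $u(p)=(u(p_j))_j$. For small $c\in\mathcal E$, define
\[
(T_cz)_j=z_j\big(1+w_c(p_j)\big)-w_{cz}(p_j),\qquad\ell_c(u)=\sum_jm_jc_j\big(T_c^{-1}u(p)\big)_j.
\]
The matrix $T_c=\mathrm{Id}+O(|c|)$ fixes $(1,\dots,1)$, so $\ell_c(1)=0$. The map $c\mapsto(\ell_c(x_1),\dots,\ell_c(x_n))$ has derivative $c\mapsto\sum m_jc_jp_j$ at $0$, and this derivative maps $\mathcal E$ onto $\R^n$. Since $\dim\mathcal E=n+1$, the implicit function theorem gives arbitrarily small $c\ne0$ for which $\ell_c$ annihilates affine functions. Fix such a $c$.

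Apply Lemma~\ref{lem:wp}(iv) to $\ell_c$. Unless the resulting field already has compact support, apply case (A) of Proposition~\ref{prop:screen} to it. We obtain a coefficient $a_1$ and a compactly supported regular solution $v$ of $L_{a_1}^*v=\ell_c$. We arrange that $a_1=a$ on a ball containing the supports of all $w_{c'}$ with $c'\in\mathcal E$. After a dilation and a translation, all these supports and $\supp(a_1-I)$ lie in $\Omega$. Then
\begin{equation}\label{eq:compat}
\ell_c(u)=0\quad\text{for every regular solution of }L_{a_1}u=0\text{ in }\Omega.
\end{equation}

\emph{Step 3: the second operator.} Put $\rho=1+w_c>0$. For a solution $u$ as in \eqref{eq:compat}, set
\[
z=T_c^{-1}u(p),\qquad\widetilde u=\frac{u+w_{cz}}\rho.
\]
By \eqref{eq:compat}, $cz\in\mathcal E$. So $\widetilde u=u$ near $\p\Omega$, and both the numerator and the denominator solve the equation for $a_1$ away from the $p_j$. Consequently
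\begin{equation}\label{eq:drift}
L_{a_1}\widetilde u+2\,a_1\nabla\log\rho\cdot\nabla\widetilde u=0\qquad\text{away from the }p_j.
\end{equation}
Near $p_j$ we have $\widetilde u=z_j+R_j/\rho$, where $R_j=u+w_{cz}-z_j\rho$. The singular terms in $R_j$ cancel, and $R_j(p_j)=0$ by the definition of $T_c$. With $r=|x-p_j|$, Lemma~\ref{lem:wp}(i) and its proof give
\[
R_j\in C^1\cap W^{2,n},\qquad R_j=O(r),\qquad D^i\rho=O(|c|r^{1/2-i})\quad(i=1,2).
\]
Hence $\widetilde u$ is $C^1$ and $|D^2\widetilde u|\le C(|D^2R_j|+r^{-1/2})$. In particular, $\widetilde u\in W^{2,n}_{\rm loc}$.

Apply this construction to the coordinate functions, and put $Y=(\widetilde{x_1},\dots,\widetilde{x_n})$. The same estimates give $\|Y-\mathrm{Id}\|_{C^1}=O(|c|)$. Before the dilation, the constant here depends only on the data fixed in Step~1. For small $c$, the map $Y$ is therefore a $C^1\cap W^{2,n}$ diffeomorphism of $\Omega$, equal to the identity near $\p\Omega$. It is $C^{2,\alpha}$ away from the $p_j$ for every $\alpha<1$. Define
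\[
a_2=(DY\,a_1\,DY^T)\circ Y^{-1}.
\]
Then (i) holds. Since the components of $Y$ also satisfy \eqref{eq:drift}, the chain rule gives $L_{a_2}(\widetilde u\circ Y^{-1})=0$. For $u=u_1$ given by Lemma~\ref{lem:wp}(ii), the function $u_2=\widetilde u\circ Y^{-1}$ lies in $W^{2,n}(\Omega)$ and equals $u_1$ near $\p\Omega$. It is unique by the ABP estimate. This proves (ii).

\emph{Step 4: the operators are not proportional.} Suppose that $a_2=\mu a_1$, and choose $j$ with $c_j\ne0$. Let $\mathcal A$ be a spherical shell about $p_j$ such that $\mathcal A$ and $Y(\mathcal A)$ both lie in the outer half of $O_j$, where $a_1=I$. Then $Y$ is smooth and conformal on $\mathcal A$. By Liouville's theorem it is a M\"obius map there.

If this map has a finite pole $x_0$, then $DY$ is a positive multiple of $\mathcal O(I-2\nu\otimes\nu)$, where $\mathcal O$ is a fixed orthogonal matrix and $\nu=(x-x_0)/|x-x_0|$. Since $DY$ is close to $I$, the vector $\nu$ cannot take all directions on $\mathcal A$. So $\mathcal A$ does not enclose the pole.

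The Kelvin factor $\rho_0=(\det DY)^{(n-2)/(2n)}$ therefore extends harmonically to the ball enclosed by $\mathcal A$. Also $\rho_0Y$ is harmonic, so $\Delta Y+2\,DY\,\nabla\log\rho_0=0$. Comparing with \eqref{eq:drift}, we find that $\rho$ is a constant multiple of $\rho_0$ on $\mathcal A$. Thus the spherical mean $\bar\rho(r)$ of $\rho$ about $p_j$ is constant there.

On the other hand, $(1+\kappa)\bar\rho''+(n-1)r^{-1}\bar\rho'=0$ throughout $O_j\setminus\{p_j\}$, and $\bar\rho'=c_j/(2\sqrt r)$ for small $r$. So $\bar\rho'$ never vanishes. This contradiction proves (iii).
\end{proof}

\end{document}
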